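\documentclass[11pt,reqno]{article}

\title{Transience of percolation clusters on graphs without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\maketitle

\begin{abstract}
We consider bond percolation on an arbitrary graph of bounded degree whose
Green function tends to zero at large distances. Suppose that at parameter $p$
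the vertices percolate with probabilities bounded away from zero. We show that
at every larger parameter all infinite clusters are transient, and that
percolation preserves the capacity of each finite set up to a constant factor,
with a failure probability exponentially small in that capacity. No symmetry,
isoperimetric inequality or uniqueness of the infinite cluster is assumed. The
known transience theorems for $\Z^d$, for wedges and for transitive graphs are
special cases. We also prove a version for finite graphs. The proof compares
percolation with the spherical model, by way of random forests.
\end{abstract}

\section{Introduction}

By P\'olya's theorem the lattice $\Z^d$ is transient when $d\geq3$. Grimmett,
Kesten and Zhang \cite{GKZ} showed that its supercritical percolation cluster
is transient too. Much thinner graphs behave in the same way. For a positive
increasing function $h$, T.~Lyons \cite{Ly} found that the wedge
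\[
\W_h=\{(x,y,z)\in\Z^3 : x\geq 0,\ |z|\leq h(x)\}
\]
is transient exactly when $\sum_j 1/(jh(j))<\infty$. Answering a question of
H\"aggstr\"om and Mossel \cite{HM}, Angel, Benjamini, Berger and Peres
\cite{ABBP} proved that every transient wedge has a transient supercritical
cluster. Their method is to reroute a flow around the closed edges, and it
relies on the short detours that are available in $\Z^3$.

Benjamini, Lyons and Schramm \cite{BLS} conjectured that the infinite clusters
of every transient Cayley graph are transient. Hutchcroft \cite{Hu} proved this
for transitive graphs and $p$ near $1$. Diskin, Easo, Radhakrishnan, Sudakov
and Tassion \cite{DERST} recently obtained it for all $p>p_c$, from their
theorem on supercritical sharpness; see also \cite{DLRSV}. Following Pete
\cite{Pe}, these proofs establish an anchored isoperimetric inequality for the
cluster and then apply Thomassen's criterion \cite{Th}. This works because a
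transient transitive graph has good isoperimetry. For general graphs, Easo,
Severo and Tassion \cite{EST} showed that a bounded Green function implies
$p_c<1$, extending \cite{DGRSY}.

These results leave the question of whether an assumption on the random walk
alone can make the clusters transient, when $p$ is not close to $1$. Our main
result is that it can. Let $g(x,y)$ be the expected number of visits to $y$ by
simple random walk started at $x$, divided by the degree of $y$, and let $d$ be
the graph metric. The only assumption, besides bounded degree, is
\begin{equation}\label{eq:green}
\lim_{r\to\infty}\ \sup\{g(x,y): d(x,y)\geq r\}=0 .
\end{equation}

\begin{thm}\label{thm:main}
Let $G$ be an infinite connected graph of bounded degree which satisfies
(\ref{eq:green}), and suppose that
\begin{equation}\label{eq:unif}
\inf_x \P_p(x\leftrightarrow\infty)>0 .
\end{equation}
Then for every $q>p$, a.s.\ every infinite cluster of $q$-percolation on $G$ is
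transient.
\end{thm}

The theorem becomes false if (\ref{eq:green}) is weakened to transience, and
also if (\ref{eq:unif}) is weakened to $p>p_c$. Condition (\ref{eq:green})
allows the isoperimetric profile of $G$ to grow arbitrarily slowly, so
Thomassen's criterion may fail for $G$ itself. Examples are given in Remark
\ref{rem:examples}.

We will measure how much conductance is lost. For disjoint sets of vertices,
the effective conductance $\C(A,B)$ is the minimum of the energy
$\sum_{uv\in E}(f(u)-f(v))^2$ over functions equal to $1$ on $A$ and to $0$ on
$B$. The capacity $\capa(A)$ of a finite set is the infimum of the energy over
finitely supported functions equal to $1$ on $A$. We write $\C_\omega$ and
$\capa_\omega$ when the sum is restricted to a set of edges $\omega$.

\begin{defn}
An {\bf independent percolation} is a random set of edges $\omega$ which
contains each edge $e$ independently, with a probability $p_e\in[0,1]$ that may
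depend on $e$. It is {\bf $(\theta,n)$-percolating} if every vertex has
probability at least $\theta$ of lying in a cluster with at least $n$ vertices.
We denote by $\omega^\ep$ the union of $\omega$ with an independent Bernoulli
percolation of parameter $\ep$.
\end{defn}

Theorem \ref{thm:main} is a special case of the next statement, whose
hypothesis on the percolation involves only one finite scale.

\begin{thm}\label{thm:cap}
Let $G$ be an infinite connected graph of bounded degree which satisfies
(\ref{eq:green}), and let $\theta,\ep\in(0,1]$. There are $n$ and $c>0$ such
that the following holds for every $(\theta,n)$-percolating independent
percolation $\omega$ on $G$.
\\(A) For every finite set of vertices $A$,
\begin{equation}\label{eq:cap}
\P\big(\capa_{\omega^\ep}(A)<c\capa(A)\big)\leq e^{-c\capa(A)} .
\end{equation}
(B) A.s., every infinite cluster of $\omega^\ep$ is transient.
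\end{thm}

Since $\capa_{\omega^\ep}(A)\leq\capa(A)$, the order of magnitude in
(\ref{eq:cap}) is the right one. Here are two consequences.

\begin{cor}\label{cor:known}
Let $G$ be a transient transitive graph and $q>p_c(G)$, or let $G$ be a
transient wedge and $q>p_c(\Z^3)$. Then conclusions (A) and (B) hold for
$q$-percolation on $G$.
\end{cor}

Conclusion (B) here is the result of \cite{GKZ}, \cite{ABBP} and \cite{DERST}.
For transitive graphs our proof uses neither supercritical sharpness nor the
structure theory of groups of polynomial growth, and we know of no earlier
proof of (A) in this generality.

\begin{cor}\label{cor:sprinkle}
Let $G$ be as in Theorem \ref{thm:cap}, and let $X$ be any spanning subgraph of
$G$ without finite components. For every $\ep>0$, a.s.\ all components of
$X^\ep$ are transient.
\end{cor}

For $G=\Z^d$, $d\geq3$, this follows from a theorem of Benjamini and Tassion
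\cite{BT}.

The method also applies to finite graphs. In the next theorem and below, a
{\bf profile} is a nondecreasing function $\varphi:\N\to(0,\infty)$ which tends
to infinity.

\begin{thm}\label{thm:finite}
For every $\Delta$, every $\theta,\ep\in(0,1)$ and every profile $\varphi$,
there are $n$ and $c>0$ with the following property. Let $G$ be a finite
connected graph with degrees at most $\Delta$, and let $\omega$ be an
independent percolation on $G$. Suppose that
\\(I) for all $k$, $\C(S,S')\geq\varphi(k)$ whenever $S$ and $S'$ are disjoint
connected sets with at least $k$ vertices each, and
\\(II) $\omega$ is $(\theta,n)$-percolating.
\\Then for any two disjoint nonempty sets of vertices $A$ and $B$,
\[
\P\big(\C_{\omega^\ep}(A,B)<c\,\C(A,B)\big)\leq e^{-c\,\C(A,B)} .
\]
\end{thm}

In particular, any two vertices are at bounded resistance from each other with
probability bounded away from zero. Expanders and tori of dimension at least
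three satisfy (I).

In section \ref{sec:main} we prove Theorem \ref{thm:cap} and its corollaries,
using two lemmas on finite networks. The first lemma concerns the spherical
model and is proved in section \ref{sec:sph}. The second is proved in section
\ref{sec:forest}, from an integral formula for random forests due to
Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS}. Section \ref{sec:finite}
contains the proof of Theorem \ref{thm:finite}. Standard facts on electrical
networks can be found in \cite{LP}.

\section{Proof of Theorem \ref{thm:cap}}\label{sec:main}

By a {\bf network} we mean a finite connected multigraph with positive edge
weights $\beta_e$. Loops are always discarded. For a positive function $X$ on
the vertices, let
\begin{equation}\label{eq:RX}
R_X(x,z)=\min_i\ \sum_{e=uv} i(e)^2\,\frac{\sqrt{X_uX_v}}{\beta_e},
\end{equation}
where $i$ ranges over unit flows from $x$ to $z$, and let $R_X(z,z)=0$. This is
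the effective resistance for the conductances $\beta_e/\sqrt{X_uX_v}$.

\begin{lemma}\label{lem:sph}
Every network has a unique symmetric matrix $Q$, with entries in $(0,1]$, such
that for each vertex $z$ the function $\Lambda_x=Q_{xz}^{-2}$ satisfies
\begin{equation}\label{eq:fixed}
\Lambda_x=1+5R_\Lambda(x,z)\qquad\text{for all }x .
\end{equation}
For a nonempty set of vertices $S$, let $Q^S$ be the matrix of the network in
which $S$ is identified to one vertex, and let $Q^S_{xy}$ be its entry at the
images of $x$ and $y$. Then:
\\(A) $Q^S_{xy}\geq Q_{xy}$ for all $x,y$.
\\(B) $Q_{xz}\geq Q_{xy}Q_{yz}$ for all $x,y,z$, and
$Q_{xy}\geq\beta_e/(\beta_e+5)$ if $e$ joins $x$ to $y$.
\\(C) If $x\in S$, then $Q_{xz}\geq Q^S_{xz}\cdot\min_{y\in S}Q_{xy}$ for all
$z$.
\end{lemma}

\begin{lemma}\label{lem:sample}
Let $\omega$ be a fixed set of edges in a finite connected multigraph, let
$K>0$ and $0<\gamma<1/2$, and let $Q$ be the matrix for the weights
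$\beta_e=\gamma+K\one_{\{e\in\omega\}}$. Then for distinct vertices $a$ and
$z$,
\[
\E\,\C_{\omega^{2\gamma}}(a,z)\geq\frac{1}{(K+1)(Q_{az}^{-2}-1)} .
\]
\end{lemma}

Here is the plan. We give a large weight to the open edges and a small weight
to the closed ones. By Lemma \ref{lem:sample}, it is enough to bound
$\max_x\E\Lambda_x$. A vertex $x$ can reach a very large set $S$ by crossing
few closed edges, and part (C) lets us contract $S$ at a cost which does not
depend on its size. The contraction erases everything that was revealed while
finding $S$. Since $S$ has a large capacity, (\ref{eq:fixed}) then bounds
$\E\Lambda_x$ by a constant plus a small multiple of the maximum.

We first carry this out in finite volume.

\begin{lemma}\label{lem:volume}
For every $\Delta$, every $\theta\in(0,1]$, $\ep\in(0,1)$ and every profile
$\varphi$, there are $n$ and $c_0>0$ with the following property. Let $G=(V,E)$
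be a connected graph, finite or infinite, with degrees at most $\Delta$. Let
$Z\subseteq V$ be nonempty with $V\setminus Z$ finite, and let $\omega$ be an
independent percolation on $G$. Suppose that
\\(I) for all $k\leq n$, $\C(S,Z)\geq\varphi(k)$ whenever
$S\subseteq V\setminus Z$ is connected and $|S|\geq k$, and
\\(II) $\omega$ is $(\theta,n)$-percolating.
\\Then $\E\,\C_{\omega^\ep}(A,Z)\geq c_0\,\C(A,Z)$ for every
$A\subseteq V\setminus Z$.
\end{lemma}

\begin{proof}
Put
\[
\gamma=\ep/2,\qquad L=(1+5/\gamma)^2,\qquad \delta=1/(2L).
\]
Choose $J$ with $(1-\delta)^J<\theta$, and then integers
$0=r_0<r_1<\dots<r_J$ with
\begin{equation}\label{eq:scales}
\varphi(r_{j+1})\geq 80L^{r_j+1}/\gamma\qquad(0\leq j<J).
\end{equation}
A ball of radius $r_J$ has at most $b=(\Delta+1)^{r_J}$ vertices. Let $n=b+1$
and $K=10b$.

Identify $Z$ to a single vertex $z$, and give the edges the random weights
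$\beta_e=\gamma+K\one_{\{e\in\omega\}}$. In this network set
\[
\Lambda_x=Q_{xz}^{-2},\qquad M=\max_x\E\Lambda_x .
\]
The network is finite, so $M<\infty$. For a nonempty $S\subseteq V\setminus Z$,
let $\Lambda(S)=(Q^S_{xz})^{-2}$, where $x$ is any vertex of $S$. Note that
$\Lambda(S)$ does not depend on the edges with both endpoints in $S$.

Let $i$ be the unit current from $S$ to $Z$ in $G$. It is deterministic, and
its energy is $1/\C(S,Z)$. Use it as a test flow in (\ref{eq:fixed}) for the
network in which $S$ is identified. By Lemma \ref{lem:sph}~(A),
\[
\Lambda(S)\leq1+\frac5\gamma\sum_{e=uv}i(e)^2\sqrt{\Lambda_u\Lambda_v}.
\]
Hence, by Cauchy--Schwarz, for every deterministic $S$,
\begin{equation}\label{eq:set}
\E\Lambda(S)\leq1+\frac{5M}{\gamma\,\C(S,Z)} .
\end{equation}

We now bound $M$. Fix $x\in V\setminus Z$, and write $B(x,r)$ for the ball in
$G$. Let $E_j$ be the event that $\omega$ contains a path from $B(x,r_j)$ to a
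vertex at distance $r_{j+1}$ from $x$. It depends only on the edges that lie in
$B(x,r_{j+1})$ but not in $B(x,r_j)$, so $E_0,\dots,E_{J-1}$ are independent.
All of them occur when the cluster of $x$ has at least $n$ vertices. By (II)
and the choice of $J$, there is a $j<J$ with
\begin{equation}\label{eq:annulus}
\P(E_j)>1-\delta .
\end{equation}
Write $r=r_j$, $\ell=r_{j+1}$ and $B=B(x,\ell)$. For $y\in B$, let $D(y)$ be
the least number of edges outside $\omega$ on a path from $x$ to $y$ within
$B$. Define
\[
T=\min\{D(y): d(x,y)=\ell\},\qquad U=\{y\in B: D(y)\leq T\}.
\]
For $u\subseteq B$, let $u^+$ consist of $u$ and its neighbors in $B$. We need
two facts, whose proofs are postponed.

\begin{claim}\label{cl:explore}
(A) The event $\{T=t,\,U=u\}$ depends only on the edges with both endpoints in
$u^+$.
\\(B) $\E L^T\leq2L^r$.
\end{claim}

Suppose that $T=t$ and $U=u$. Every $y\in u^+$ is joined to $x$ by a
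self-avoiding path in $B$ with at most $t+1$ closed edges and at most $b$ open
ones. By Lemma \ref{lem:sph}~(B),
\begin{equation}\label{eq:kappa}
Q_{xy}\geq\Big(\frac{K}{K+5}\Big)^{b}\Big(\frac{\gamma}{\gamma+5}\Big)^{t+1}
\geq\frac12L^{-(t+1)/2},
\end{equation}
where $y$ stands for $z$ if $y\in Z$. If $u^+$ meets $Z$, this gives
$\Lambda_x\leq4L^{t+1}$. Otherwise Lemma \ref{lem:sph}~(C) gives
\[
\Lambda_x\leq4L^{t+1}\Lambda(u^+).
\]
In the second case $u^+$ is connected and has more than $\ell$ vertices, so
$\C(u^+,Z)\geq\varphi(\ell)$. Moreover, $\Lambda(u^+)$ is independent of the
event $\{T=t,\,U=u\}$, by Claim \ref{cl:explore}~(A). Sum over $t$ and $u$, and
use (\ref{eq:set}), Claim \ref{cl:explore}~(B) and (\ref{eq:scales}):
\[
\E\Lambda_x
\leq4\,\E L^{T+1}\Big(1+\frac{5M}{\gamma\varphi(\ell)}\Big)
\leq8L^{r+1}+\frac{40L^{r+1}}{\gamma\varphi(\ell)}M
\leq8L^{r_J}+\frac M2 .
\]
This bound also holds for $\Lambda_z=1$. Taking the maximum over $x$, we get
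$M\leq16L^{r_J}$.

Finally, let $A\subseteq V\setminus Z$ be nonempty. Condition on $\omega$, and
apply Lemma \ref{lem:sample} to the graph in which each of $A$ and $Z$ is
identified to a vertex. By Jensen's inequality and (\ref{eq:set}),
\[
\E\,\C_{\omega^\ep}(A,Z)\geq\frac1{(K+1)\,\E(\Lambda(A)-1)}
\geq\frac{\gamma}{80(K+1)L^{r_J}}\;\C(A,Z). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:explore}]
(A) Suppose that $T=t$ and $U=u$ in some configuration. A path in $B$ which
starts at $x$ and has at most $t$ closed edges stays in $u$. A path in $B$
which starts at $x$ and leaves $u$ has used more than $t$ closed edges on first
arriving outside $u$, and all of them lie in $u^+$. Therefore changing edges
that do not lie in $u^+$ changes neither the set $\{D\leq t\}$ nor the values
of $D$ on it. In particular, $T$ and $U$ are unchanged.

(B) Let $D'(y)$ be the least number of closed edges on a path within $B$ from
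$B(x,r)$ to $y$. Then $D\leq r+D'$. If $T\geq r+k$, each of the sets
$\{D'\leq m\}$, $0\leq m<k$, contains $B(x,r)$ and contains no vertex at
distance $\ell$ from $x$. The edges of $B$ that leave the $m$-th set are
closed, and they join $\{D'=m\}$ to $\{D'=m+1\}$. So the complement of $E_j$
occurs $k$ times disjointly. By the BK inequality \cite{BK} and
(\ref{eq:annulus}), $\P(T\geq r+k)\leq\delta^k$. Thus
$\E L^T\leq L^r\sum_{k\geq0}(L\delta)^k=2L^r$.
\end{proof}

The next lemma converts a lower bound on the mean into a tail bound.

\begin{lemma}\label{lem:conc}
Let $\omega$ be an independent percolation on a finite multigraph, and let
$Y=\C_\omega(A,Z)$. Then $\P(Y\leq\E Y/4)\leq e^{-\E Y/32}$.
\end{lemma}

\begin{proof}
Take two configurations $\omega$ and $\omega'$. Let $i$ be the current in
$\omega$ when $A$ is held at voltage $1$ and $Z$ at voltage $0$. Its strength
and its energy both equal $Y(\omega)$. Let $f$, with values in $[0,1]$, attain
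the minimum that defines $Y(\omega')$. Summation by parts gives
\[
Y(\omega)=\sum_{uv\in\omega}i(uv)\big(f(u)-f(v)\big)
\leq\frac{Y(\omega)+Y(\omega')}2+\sum_{e\in\omega\setminus\omega'}|i(e)| .
\]
Let $s=\E Y/4$, and assume that $\P(Y\leq s)>0$. Consider the convex distance
\[
\rho(\omega)=\sup_{\alpha\geq0,\ \|\alpha\|_2=1}\ \
\min_{\omega':Y(\omega')\leq s}\ \sum_{e\in\omega\triangle\omega'}\alpha_e .
\]
If $Y>s$, the choice $\alpha=|i|/\sqrt Y$ shows that
$\rho^2\geq(Y-s)^2/(4Y)\geq(Y-2s)/4$. The resulting bound
$\rho^2\geq(Y-2s)/4$ is trivially true if $Y\leq s$. Talagrand's inequality for
product measures \cite[Theorem 4.1.1]{Ta} states that
$\P(Y\leq s)\,\E e^{\rho^2/4}\leq1$. By Jensen's inequality,
$\P(Y\leq s)\leq e^{-(\E Y-2s)/16}$.
\end{proof}

We also need to express (\ref{eq:green}) in terms of capacities.

\begin{lemma}\label{lem:profile}
An infinite connected graph of bounded degree satisfies (\ref{eq:green}) if and
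only if there is a profile $\varphi$ such that $\capa(S)\geq\varphi(|S|)$ for
all finite nonempty $S$.
\end{lemma}

\begin{proof}
Assume (\ref{eq:green}). The function $g(x,\cdot)$ is the voltage of the unit
current from $x$ to infinity. It is largest at $x$ and changes by at most $1$
along an edge, so $\sup g<\infty$. The average of these currents over $x\in S$
is a unit flow from $S$ to infinity. Hence, for every $r$,
\[
\frac1{\capa(S)}\leq\frac1{|S|^2}\sum_{x,y\in S}g(x,y)
\leq\frac{(\Delta+1)^r\sup g}{|S|}+\sup_{d(x,y)\geq r}g(x,y),
\]
where $\Delta$ bounds the degrees. This provides the profile.

Conversely, a profile makes the graph transient. Suppose that $g(x,y)>t>0$.
Then $f(y)>t$, where $f$ is the Green function from $x$ for the walk killed
outside a large ball. By the maximum principle, $f>t$ along some path $S$ from
$y$ to $x$. The function $\min(f/t,1)$ has energy at most $1/t$, so
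$\varphi(d(x,y)+1)\leq\capa(S)\leq1/t$. This bounds $d(x,y)$ in terms of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap}]
Let $\varphi$ be given by Lemma \ref{lem:profile}, and take $n$ and $c_0$ from
Lemma \ref{lem:volume}, with $\ep/2$ in place of $\ep$. Put $c=c_0/32$. Write
$\omega^\ep=\sigma\cup\xi$, where $\sigma=\omega^{\ep/2}$ and $\xi$ is an
independent Bernoulli percolation with a positive parameter.

(A) Fix a vertex $o$ and let $Z_m=V\setminus B(o,m)$. Since
$\C(S,Z_m)\geq\capa(S)$, Lemmas \ref{lem:volume} and \ref{lem:conc} show that
for all large $m$,
\[
\P\big(\C_\sigma(A,Z_m)<c\capa(A)\big)\leq e^{-c\capa(A)} .
\]
As $m\to\infty$, $\C_\sigma(A,Z_m)$ decreases to $\capa_\sigma(A)$. So
(\ref{eq:cap}) holds for $\sigma$, and therefore for $\omega^\ep$.

(B) We count contacts between clusters, as in \cite{Hu}. Let $\T$ be the set of
vertices in transient clusters of $\sigma$. Let $I$ be the cluster of $o$ in
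$\omega^\ep$, and let $N$ be the number of edges of $G$ which join a vertex of
$I$ to a vertex of $\T$.

For a finite set $S$, let $\Psi(S)$ be the number of edges of $G$ from $S$ to
transient clusters of the restriction of $\sigma$ to $V\setminus S$. Then
\[
\capa_\sigma(S)\leq\Psi(S).
\]
Indeed, only finitely many clusters of the restriction are adjacent to $S$. On
each of these that is not transient, take a finitely supported function of
arbitrarily small energy which equals $1$ at the neighbors of $S$. Extend by
$1$ on $S$ and by $0$ elsewhere.

Now explore $I$ from $o$, one edge at a time, and stop as soon as a set $S$ of
$m$ vertices has been found. All revealed edges touch $S$, while $\Psi(S)$
depends only on the other edges. Also $N\geq\Psi(S)$. By (\ref{eq:cap}) for
$\sigma$,
\[
\P\big(|I|\geq m,\ N<c\varphi(m)\big)\leq e^{-c\varphi(m)} .
\]
So $N=\infty$ a.s.\ on the event that $I$ is infinite.

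Next, condition on $\sigma$ and on the states in $\xi$ of the edges that do not
touch $\T$. If $o\notin\T$, this determines the cluster $I'$ of $o$ in the
restriction of $\omega^\ep$ to $V\setminus\T$. If $I$ misses $\T$ and
$N=\infty$, then $I=I'$, there are infinitely many edges between $I'$ and $\T$,
and none of them is in $\xi$. This has conditional probability $0$. Hence,
a.s., if $I$ is infinite then it contains a transient subgraph.
\end{proof}

Theorem \ref{thm:main} follows by writing $q=p+(1-p)\ep$. Corollary
\ref{cor:sprinkle} is the case $p_e=\one_{\{e\in X\}}$.

\begin{proof}[Proof of Corollary \ref{cor:known}]
We check (\ref{eq:green}), and (\ref{eq:unif}) for some $p<q$. On a transitive
graph (\ref{eq:unif}) holds for every $p>p_c$. By Cauchy--Schwarz, the
transition probabilities $P^{2k}(x,y)$ and $P^{2k+1}(x,y)$ are at most
$P^{2k}(o,o)$, which is summable. Since $P^k(x,y)=0$ for $k<d(x,y)$, we get
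(\ref{eq:green}).

Let $\W_h$ be transient, and let $\W^\pm=\W_h\cap\{\pm z\geq0\}$. Identifying
each vertex of $\W_h$ with its mirror image shows that $\W^+$ is transient. So
$\W^+$ and $\W^-$ carry unit flows $i^+$ and $i^-$ of finite energy from the
origin. Since $h$ is increasing, $v+\W^+\subseteq\W_h$ for $v\in\W^-$, and
$v+\W^-\subseteq\W_h$ for $v\in\W^+$.

Given a finite set $S$, we may assume that at least half of it lies in $\W^-$.
Average the translates of $i^+$ by the points of $S\cap\W^-$. The inner product
of two translates of a square summable function tends to $0$ with the distance
between them. Hence the energy of the average is bounded, and tends to $0$
uniformly as $|S|\to\infty$. Lemma \ref{lem:profile} gives (\ref{eq:green}).

By the same inclusions, every vertex of $\W_h$ percolates with probability at
least that of the origin in $\W^+$. As $h$ is unbounded, $\W^+$ contains a
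translate of $\N^2\times\{0,\dots,k\}$ for every $k$. Grimmett and Marstrand
\cite{GM} proved that the critical values of these graphs tend to $p_c(\Z^3)$.
So (\ref{eq:unif}) holds for every $p>p_c(\Z^3)$.
\end{proof}

\begin{remark}\label{rem:examples}
The following three examples illustrate the hypotheses.

(a) In the binary tree, replace each edge of generation $k$ by a path of length
$k$, and then attach a copy of $\Z^2$ at every vertex. This graph is transient
and satisfies (\ref{eq:unif}) for $p>1/2$. For $q<1$, each cluster meets only
finitely many copies of $\Z^2$, and so is recurrent.

(b) In $\Z^3$, replace each edge outside the plane $\Z^2\times\{0\}$ by a path
of length $10$. This graph satisfies (\ref{eq:green}) and has $p_c\leq1/2$. At
$q=3/4$ the clusters that miss the plane are finite, and the probability of
being joined to the plane decays exponentially with the height. Test functions
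that depend only on the first two coordinates then show that all clusters are
recurrent.

(c) Take disjoint three-dimensional cubes of sides $n_k\geq k^2$, and join the
$k$-th cube to the next by a matching of $k^4$ edges. Within a cube, the
uniform measure on a set $A$ can be sent to the uniform measure on the cube by
a flow of energy $O(|A|^{-1/3})$. Since $\sum_k k^{-4/3}<\infty$, Lemma
\ref{lem:profile} gives (\ref{eq:green}). The first $k$ cubes have only $k^4$
boundary edges, however large the $n_k$ are.
\end{remark}

\begin{remark}
Our argument does not settle whether (\ref{eq:green}) can be weakened to
$\sup_x g(x,x)<\infty$ in Theorem \ref{thm:main}, or whether one may take
$q=p$.
\end{remark}

\section{The spherical model}\label{sec:sph}

In this section we prove Lemma \ref{lem:sph}. The matrix $Q$ is the correlation
matrix of the spherical model with one constraint at each vertex. This model is
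familiar as the large $N$ limit of the $O(N)$ model; see \cite{St} and, for
general graphs, \cite{BCD}. We derive everything we need directly.

Let $\beta_{xy}$ be the total weight of the edges between $x$ and $y$. We will
use the following fact several times. If $H$ is positive definite and its
off-diagonal entries are nonpositive, then for large $\lambda$
\begin{equation}\label{eq:neumann}
H^{-1}=\sum_{k\geq0}\lambda^{-k-1}(\lambda-H)^k .
\end{equation}
So $(H^{-1})_{xy}\geq0$, with strict inequality whenever $x$ and $y$ are joined
by a path of nonzero entries.

We begin with a comparison principle.

\begin{claim}\label{cl:compare}
Fix $z$. If $\Lambda>0$ satisfies (\ref{eq:fixed}), and $X>0$ satisfies
$X_x\leq1+5R_X(x,z)$ for all $x$, then $X\leq\Lambda$.
\end{claim}

\begin{proof}
Let $\lambda$ be the maximum of $X/\Lambda$, attained at $x$. The quantity
(\ref{eq:RX}) is increasing in $X$ and homogeneous of degree one. If
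$\lambda>1$, then $X_x\leq1+5\lambda R_\Lambda(x,z)<\lambda\Lambda_x$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sph}]
Uniqueness follows from Claim \ref{cl:compare}. For existence, minimize
$\tr H-5\log\det H$ over positive definite matrices with $H_{xy}=-\beta_{xy}$
for $x\neq y$. This function is the sum of $\lambda-5\log\lambda$ over the
eigenvalues of $H$, so its sublevel sets are compact and a minimizer $H$
exists. Put $Q=5H^{-1}$. Differentiating in $H_{xx}$ gives $Q_{xx}=1$. The
entries of $Q$ are at most $1$ because $Q$ is positive definite, and they are
positive by (\ref{eq:neumann}). The diagonal of the identity $HQ=5$ reads
\begin{equation}\label{eq:diag}
H_{xx}=5+\sum_{y\neq x}\beta_{xy}Q_{xy}.
\end{equation}

Fix $z$, put $\psi_x=Q_{xz}$, and let $H_z$ be $H$ with the row and column of
$z$ removed. The Schur complement formula gives
\begin{equation}\label{eq:schur}
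Q_{xy}=\psi_x\psi_y+5(H_z^{-1})_{xy}\qquad(x,y\neq z).
\end{equation}
Since $H\psi$ vanishes off $z$, the matrix
$(\psi_xH_{xy}\psi_y)_{x,y\neq z}$ is the Laplacian for the conductances
$\beta_{xy}\psi_x\psi_y$, grounded at $z$. So
$(H_z^{-1})_{xx}=\psi_x^2R_\Lambda(x,z)$, where $\Lambda=\psi^{-2}$. Taking
$y=x$ in (\ref{eq:schur}) and dividing by $\psi_x^2$ yields (\ref{eq:fixed}).

(A) Fix $y$ and put $X_x=(Q^S_{xy})^{-2}$. Identifying vertices does not
increase resistances. So equation (\ref{eq:fixed}) for $Q^S$ implies that
$X_x\leq1+5R_X(x,y)$ in the original network. Now apply Claim
\ref{cl:compare}.

(B) The first inequality follows from (\ref{eq:schur}), because
$H_z^{-1}$ has nonnegative entries. For the second, use the flow along $e$ in
(\ref{eq:fixed}), with $z=y$. This gives
\[
1\leq Q_{xy}^2+5Q_{xy}/\beta_e\leq Q_{xy}(1+5/\beta_e).
\]

(C) Let $\kappa=\min_{y\in S}Q_{xy}$, and consider the functions
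$f(y)=Q_{xy}$ and $f^S(y)=Q^S_{xy}$. Let $H^S=5(Q^S)^{-1}$ be the minimizing
matrix of the network in which $S$ is identified. By (\ref{eq:diag}) and (A),
$H_{yy}\leq H^S_{yy}$ for $y\notin S$. For such $y$ we therefore have
\[
(Hf)(y)=0,\qquad (Hf^S)(y)=(H_{yy}-H^S_{yy})f^S(y)\leq0 .
\]
Thus $k=f-\kappa f^S$ satisfies $Hk\geq0$ off $S$. Also $k\geq0$ on $S$, where
$f^S=1$. It follows that
\[
\sum_{w\notin S}H_{yw}k(w)\geq\sum_{w\in S}\beta_{yw}k(w)\geq0
\qquad(y\notin S).
\]
By (\ref{eq:neumann}) for the submatrix of $H$ indexed by the complement of
$S$, we conclude that $k\geq0$ everywhere.
\end{proof}

\section{Random forests}\label{sec:forest}

In this section we prove Lemma \ref{lem:sample}. The {\bf arboreal gas} on a
network is the random acyclic set of edges $F$, chosen with probability
proportional to $\prod_{e\in F}\beta_e$. Replacing parallel edges by one edge
of the same total weight does not change its connection probabilities. We use
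the following result of \cite{BCHS}, where it is proved for arbitrary edge
weights.

\begin{lemma}[Bauerschmidt, Crawford, Helmuth and Swan]\label{lem:bchs}
Fix a vertex $z$ in a network. For a real function $t$ on the vertices with
$t_z=0$, let $D(t)$ be the determinant of the Laplacian for the conductances
$\beta_{uv}e^{t_u+t_v}$, grounded at $z$. Let $\mu$ be the probability measure
on such functions whose Lebesgue density is proportional to
\begin{equation}\label{eq:density}
\exp\Big(-\sum_{e=uv}\beta_e\cosh(t_u-t_v)\Big)\,
\Big(D(t)\prod_{x}e^{-2t_x}\Big)^{3/2}.
\end{equation}
Then $\P(x\leftrightarrow z\text{ in }F)=\E_\mu e^{t_x}$ for every $x$.
\end{lemma}

From it we deduce that the arboreal gas is at least as well connected as the
spherical model.

\begin{lemma}\label{lem:forest}
In every network, $\P(x\leftrightarrow z\text{ in }F)\geq Q_{xz}$ for all
$x,z$.
\end{lemma}

\begin{proof}
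Write $\psi=e^t$. The proof rests on the following identity.

\begin{claim}\label{cl:ward}
For every $x$, \ $\E_\mu\psi_x^{-2}=1+5\,\E_\mu R_{\psi^{-2}}(x,z)$.
\end{claim}

Let $X_x=\E_\mu\psi_x^{-2}$. This is finite, because the network is connected
and so (\ref{eq:density}) decays faster than any exponential. For a fixed unit
flow $i$ from $x$ to $z$, Cauchy--Schwarz gives
\[
\E_\mu R_{\psi^{-2}}(x,z)
\leq\sum_{e=uv}\frac{i(e)^2}{\beta_e}\,\E_\mu\big(\psi_u^{-1}\psi_v^{-1}\big)
\leq\sum_{e=uv}i(e)^2\,\frac{\sqrt{X_uX_v}}{\beta_e}.
\]
Minimizing over $i$, we get $X_x\leq1+5R_X(x,z)$. By Claim \ref{cl:compare},
$X_x\leq Q_{xz}^{-2}$. By Jensen's inequality,
$\E_\mu\psi_x\geq X_x^{-1/2}\geq Q_{xz}$.
\end{proof}

Claim \ref{cl:ward} is a Ward identity, of the kind used for the model with
exponent $1/2$ by Disertori, Spencer and Zirnbauer \cite{DSZ}. We obtain it
from the change of variables of Sabot, Tarr\`es and Zeng \cite{STZ}.

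\begin{proof}[Proof of Claim \ref{cl:ward}]
The case $x=z$ is trivial. In this proof, vectors and matrices are indexed by
the vertices other than $z$. Put
\[
\eta_y=\beta_{yz},\qquad
v_y=\frac1{\psi_y}\Big(\eta_y+\sum_{w\neq y,z}\beta_{yw}\psi_w\Big),
\]
and let $H$ have diagonal $v$ and off-diagonal entries $-\beta_{yw}$. Then
$H\psi=\eta$, and $(\psi_yH_{yw}\psi_w)$ is the grounded Laplacian of Lemma
\ref{lem:bchs}. So $H$ is positive definite, and
\begin{equation}\label{eq:H}
\det H=D(t)\prod_ye^{-2t_y},\qquad
(H^{-1})_{xx}=\psi_x^2\,R_{\psi^{-2}}(x,z).
\end{equation}
Conversely, if $v$ is such that $H$ is positive definite, then
$\psi=H^{-1}\eta$ is strictly positive, by (\ref{eq:neumann}) and
connectedness. Hence $t\mapsto v$ is a bijection onto the set of such $v$. Its
derivative is $\partial v_y/\partial t_w=-\psi_y^{-1}H_{yw}\psi_w$, so its
Jacobian has absolute value $\det H$. Finally,
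\[
2\sum_{e=yw}\beta_e\cosh(t_y-t_w)=\sum_yv_y+\langle\eta,\psi\rangle .
\]
Therefore the density of $v$ under $\mu$ is proportional to
\begin{equation}\label{eq:vdensity}
\one_{\{H\text{ positive definite}\}}\,(\det H)^{1/2}
\exp\Big(-\frac12\sum_yv_y-\frac12\langle\eta,H^{-1}\eta\rangle\Big).
\end{equation}

Condition on $(v_y)_{y\neq x}$. Let $H'$ and $\eta'$ be obtained by deleting
the index $x$, let $b=(\beta_{xy})_{y\neq x,z}$, and set
\[
s=v_x-\langle b,H'^{-1}b\rangle,\qquad a=\eta_x+\langle b,H'^{-1}\eta'\rangle .
\]
The conditioning fixes $a$, while $s$ ranges over $(0,\infty)$. Block inversion
gives
\[
\det H=s\det H',\qquad (H^{-1})_{xx}=\frac1s,\qquad \psi_x=\frac as,
\]
\[
\langle\eta,H^{-1}\eta\rangle=\langle\eta',H'^{-1}\eta'\rangle+\frac{a^2}s .
\]
In particular $a>0$. By (\ref{eq:vdensity}), the conditional density of $s$ is
proportional to $\pi(s)=s^{1/2}\exp(-s/2-a^2/(2s))$. Now
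\[
\big(s^2\pi(s)\big)'=\tfrac12\,(5s+a^2-s^2)\,\pi(s),
\]
and the integral of the left side over $(0,\infty)$ is zero. So $s^2/a^2$ and
$1+5s/a^2$ have the same conditional expectation. This proves the claim, since
$s^2/a^2=\psi_x^{-2}$ and, by (\ref{eq:H}), $s/a^2=R_{\psi^{-2}}(x,z)$.
\end{proof}

It remains to pass from connectivity of the forest to conductance. Adding a
random spanning tree to an independent sample of edges biases the sample by its
number of spanning trees, and this bias cancels the denominator in Kirchhoff's
formula. The same cancellation underlies volume sampling \cite{DW}.

\begin{proof}[Proof of Lemma \ref{lem:sample}]
Replace each edge by a {\it weak} edge of weight $\gamma$, and add, in parallel
to each edge of $\omega$, a {\it strong} edge of weight $K$. Let $F$ be the
arboreal gas on this network, and let $W$ be the vertex set of the tree of $F$
that contains $z$. By Lemma \ref{lem:forest},
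\[
m:=\P(a\in W)\geq Q_{az}.
\]
Let $\xi$ contain each weak edge with probability $\gamma$, independently of
the other edges and of $F$. Let $\zeta$ be the union of $\xi$ with the weak
edges of $F$. Given the states of all other edges, a weak edge is in $F$ with
probability $0$ or $\gamma/(1+\gamma)$. Hence $\zeta$ is stochastically
dominated by Bernoulli percolation of parameter $2\gamma$.

For a set $\sigma$ of weak edges, let $c_\sigma$ be the edge function equal to
$K$ on the strong edges, to $1$ on $\sigma$, and to $0$ on the other weak
edges. Observe that $\E c_\xi$ is the weight function of the network. Let $w$
be a set of vertices containing $a$ and $z$, and let $E(w)$ be the set of edges
within $w$. For an edge function $c$, let $\tau_w(c)$ be the sum of
$\prod_ec(e)$ over the spanning trees of $w$. Let $\tau'_w(c)$ be the same sum
over the spanning forests of $w$ that have two trees, one containing $a$ and
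the other $z$. Let $Y_w$ be the total weight of the forests on the complement
of $w$, divided by the total weight of all forests.

Fix a set $\sigma$ of weak edges in $E(w)$. Consider a spanning tree of $w$
with $k$ strong edges and $l$ weak edges, the latter all in $\sigma$. It is the
tree of $z$ in $F$ with probability $Y_wK^k\gamma^l$. Given this, the
probability that $\zeta\cap E(w)=\sigma$ is
$\gamma^{-l}\,\P(\xi\cap E(w)=\sigma)$. Summing over trees,
\begin{equation}\label{eq:bias}
\P\big(W=w,\ \zeta\cap E(w)=\sigma\big)
=Y_w\,\tau_w(c_\sigma)\,\P\big(\xi\cap E(w)=\sigma\big).
\end{equation}

On the event $a\in W$, let $R$ be the effective resistance between $a$ and $z$
within $W$, for the conductances $c_\zeta$. By Kirchhoff's formula,
$R=\tau'_W(c_\zeta)/\tau_W(c_\zeta)$. The polynomial $\tau'_w$ is affine in
each variable, so (\ref{eq:bias}) gives
\[
\E\big(R\,\one_{\{a\in W\}}\big)\leq\sum_wY_w\,\E\tau'_w(c_\xi)
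=\sum_wY_w\,\tau'_w(\E c_\xi)=1-m .
\]
For the last equality, classify the forests in which $a$ and $z$ lie in
different trees according to the union $w$ of these two trees. By
Cauchy--Schwarz,
\[
\E\big(R^{-1}\one_{\{a\in W\}}\big)\geq\frac{m^2}{1-m}\geq\frac{m^2}{1-m^2}
\geq\frac1{Q_{az}^{-2}-1}.
\]
Regard $\zeta$ as a set of edges of the original graph. When $a\in W$ we have
$R^{-1}\leq(K+1)\,\C_{\omega\cup\zeta}(a,z)$, and the lemma follows from the
stochastic domination.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

We enlarge $B$ by a bounded set, so that it can serve as the set $Z$ of Lemma
\ref{lem:volume}.

\begin{proof}
Take $n$ and $c_0$ from Lemma \ref{lem:volume}. By (II), $G$ has at least $n$
vertices. Choose a subtree of $G$ whose vertex set $Z_0$ has exactly $n$
elements and meets $B$. Put $Z=B\cup Z_0$ and $A'=A\setminus Z_0$. Since
$\C(S,Z)\geq\C(S,Z_0)$, the hypotheses of Lemma \ref{lem:volume} hold. Let
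$\sigma$ be the union of $\omega^\ep$ with the edges of the subtree, and let
$Y=\C_\sigma(A,B)$. Then
\begin{equation}\label{eq:fin}
\E\,\C_\sigma(A',Z)\geq c_0\,\C(A',Z),\qquad
\E\,\C_{\omega^\ep}(A,B)\geq\ep^n\,\E Y .
\end{equation}

Let $f$, with values in $[0,1]$, attain the minimum that defines $Y$, and let
$m=\max_{Z_0}f$. Since $f$ vanishes somewhere on the subtree, $m^2\leq nY$. The
function $f\one_{Z_0}$ has energy at most $\Delta nm^2$. The function
$f-f\one_{Z_0}$ equals $1$ on $A'$ and $0$ on $Z$. Therefore
\[
\C_\sigma(A',Z)\leq(2+2\Delta n^2)\,Y .
\]

If $A$ misses $Z_0$, then $\C(A,B)\leq\C(A',Z)$. If $A$ meets $Z_0$, then
$m=1$, so $Y\geq1/n$ in every configuration. In this case, resetting a test
function to $1$ on $A\cap Z_0$ shows that $\C(A,B)\leq\C(A',Z)+\Delta n$. In
both cases, the first inequality of (\ref{eq:fin}) gives
\[
\C(A,B)\leq\Big(\frac{2+2\Delta n^2}{c_0}+\Delta n^2\Big)\,\E Y .
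\]
By the second inequality of (\ref{eq:fin}),
$\E\,\C_{\omega^\ep}(A,B)\geq c_1\C(A,B)$, where $c_1>0$ depends only on
$\Delta$, $\theta$, $\ep$ and $\varphi$. Lemma \ref{lem:conc} now gives the
theorem with $c=c_1/32$.
\end{proof}

\end{document}
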